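\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Tor}{\mathbb T}
\newcommand{\bW}{\mathbb W}
\newcommand{\bK}{\mathbb K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\gS}{\mathfrak S}
\newcommand{\gm}{\mathfrak m}
\newcommand{\im}{\mathrm i}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\jx}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

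\title[Classical field limit of bosonic canonical ensembles]{The classical field limit of bosonic canonical ensembles:\\ optimal range of traps and interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive non-linear Gibbs measures conditioned on the renormalized mass from the bosonic canonical ensemble in dimensions $d\leq 3$. The trap grows like $|x|^s$, and the pair potential belongs to $L^p+L^\infty$ and has arbitrary sign and size. We assume $d/2+d/s+d/(2p)<2$ and show that this condition is optimal. In 1D this extends a theorem of Dinh and Rougerie from $s>6$ to $s>1$, and covers attractive contact interactions and arbitrarily dilute scalings. On the 2D and 3D tori it covers $p>1$ and $p>3$ respectively. The proof shows that, at fixed particle number, the expansion in the coupling constant converges uniformly in the mean-field limit.
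\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider $N$ bosons at temperature $T$, with Hamiltonian
\begin{equation}\label{eq:intro H}
\sum_{j=1}^N\left(-\Delta_{x_j}+|x_j|^s\right)+\frac gT\sum_{1\leq i<j\leq N}w(x_i-x_j).
\end{equation}
When $N$ and $T$ tend to infinity in a suitable way, the equilibrium state should be described by a random classical field, whose law is formally proportional to
\begin{equation}\label{eq:intro mu}
\exp\left(-\int |\nabla u|^2+|x|^s|u|^2+\frac g2\left(w*|u|^2\right)|u|^2\right)du .
\end{equation}
Whatever constraint is put on the particle number becomes a constraint on the mass $\int|u|^2$. This picture has been justified in three situations.

\medskip

\noindent\textbf{Grand-canonical ensemble, repulsive interactions.} Lewin, Nam and Rougerie~\cite{LNR15,LNR18,LNR21} and Fr\"ohlich, Knowles, Schlein and Sohinger~\cite{FKSS17,FKSS22} treated dimensions $d\leq3$; see also~\cite{Soh} for unbounded potentials. If $d\geq2$ or $s\leq 2$, the mass is almost surely infinite and has to be renormalized.

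\medskip

\noindent\textbf{Particle number cut-off, attractive interactions.} On the circle, this was done by Rout and Sohinger~\cite{RS23,RS25}, and up to the optimal mass for three-body interactions in~\cite{LNZ,FR}. Very recently, L\"u~\cite{Lu} treated the 2D and 3D tori, assuming that $-w$ has non-negative and summable Fourier coefficients. The classical measures are known to exist for more singular potentials~\cite{Bou,OOT} and in subharmonic traps~\cite{DR23,DRTW}.

\medskip

\noindent\textbf{Canonical ensemble.} Dinh and Rougerie~\cite[Theorem~2.5]{DR} proved that for $N\propto T$ the relative free energy and all reduced density matrices converge to those of~\eqref{eq:intro mu} conditioned on the mass. They assume that $d=1$, that $s>6$, and that the negative part of $w$ is in $L^p$ with $p>s/(s-2)$. To our knowledge this is the only result at fixed particle number with an infinite-dimensional one-particle space.

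\bigskip

We prove the canonical limit for every $w\in L^p+L^\infty$, without conditions on its sign, its size or its Fourier transform, as soon as
\begin{equation}\label{eq:cond}
\boxed{\ \frac d2+\frac ds+\frac d{2p}<2.\ }
\end{equation}
Here $s=\infty$ stands for a box or a torus, and $p=1$ stands for finite measures. We also show that~\eqref{eq:cond} cannot be weakened. The following cases are included.

\medskip

\noindent$\bullet$ In 1D, the theorem of~\cite{DR} holds for all $s>2$, and for all $s>1$ once the mass is renormalized.

\medskip

\noindent$\bullet$ In 1D one may take $w=-\delta_0$ directly in the quantum model, or $N^\beta w(N^\beta\cdot)$ with $w\in L^1$ and any $\beta>0$.

\medskip

\noindent$\bullet$ In 2D and 3D the theorem holds in traps and on the torus. On the torus the condition reads $p>1$ and $p>3$ respectively. It contains the Bessel potentials $\widehat w(k)=\pm\jx k^{-\beta}$ in the whole range of Bourgain~\cite{Bou}, that is $\beta>0$ for $d=2$ and $\beta>2$ for $d=3$.

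\medskip

This answers the questions on two-body interactions raised in~\cite[Section~2.4]{DR}. Summing over $N$, we also obtain the ensembles with a cut-off for the singular potentials left open in~\cite[Remark~2.2]{Lu}.

\section{Main results}

\begin{assumption}[\textbf{The one-body Hamiltonian}]\label{as:h}\mbox{}\\
Let $d\in\{1,2,3\}$. For $1\leq T\leq\infty$, the operator $h_T$ on $L^2(X)$ is one of the following.
\begin{itemize}
\item For $0<s<\infty$: $X=\R^d$ and $h_T=-\Delta+V_T$, where $V_T$ is continuous, $c|x|^s\leq V_T\leq C(1+|x|^s)$, and $V_T\to V_\infty$ locally uniformly.
\item For $s=\infty$: the Dirichlet Laplacian on $X=[0,1]^d$, or $1-\Delta$ on $X=\Tor^d$.
\end{itemize}
\end{assumption}

The main example is $V_T=|x|^s$, and the dependence on $T$ serves only in Corollary~\ref{cor:trap}. We write
\[
h=h_\infty=\sum_{j\geq1}\lambda_j|u_j\rangle\langle u_j|,\qquad q_0=\frac d2+\frac ds,
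\]
so that $\Tr h^{-q}<\infty$ if and only if $q>q_0$. Functions on the box are extended by zero.

\begin{assumption}[\textbf{The interaction potential}]\label{as:w}\mbox{}\\
Let $w_T=v_T+b$, where $v_T$ and $b$ are real and even on $\R^d$ (on $\Tor^d$ in the periodic case) and $b\in L^\infty$. We assume that~\eqref{eq:cond} holds, and that
\begin{itemize}
\item either $1<p<\infty$, and $v_T$ is bounded in $L^p$ and converges there to $v_\infty$;
\item or $d=p=1$, the $v_T$ are signed measures, the family $|v_T|$ is bounded and tight, and $v_T\to v_\infty$ against bounded continuous functions.
\end{itemize}
We put $w=v_\infty+b$.
\end{assumption}

\subsection{Quantum and classical models}

The rescaled density and the mean particle number of the free grand-canonical gas are
\[
\rho_T(x)=\frac1T\,\frac1{e^{h_T/T}-1}(x,x),\qquad N_T=T\int_X\rho_T .
\]
We consider two choices of a reference density $\varrho_T$.
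\begin{itemize}
\item The \emph{renormalized model} has $\varrho_T=\rho_T$.
\item The \emph{bare model} has $\varrho_T=0$. In this case we assume $d=p=1$, so that~\eqref{eq:cond} means $s>1$. If $s\leq2$ we also assume, as in~\cite{LNR18}, that $b\in L^{p_1}$ for some $1\leq p_1<1/(2-s)$.
\end{itemize}
For $g\in\R$ we define on $L^2_{\rm sym}(X^N)$, in the sense of quadratic forms,
\begin{align*}
H_{N,g}&=\sum_{j=1}^N (h_T)_{x_j}+gT\,\bW,\\
\bW&=\frac1{T^2}\sum_{i<j}w_T(x_i-x_j)-\frac1T\sum_j (w_T*\varrho_T)(x_j)+\frac12\int\varrho_T\,(w_T*\varrho_T).
\end{align*}
On the torus the last two terms are constants, and do not affect the Gibbs state. We set
\[
Z_{N,g}=\Tr e^{-H_{N,g}/T},\qquad \Gamma_{N,g}=\frac{e^{-H_{N,g}/T}}{Z_{N,g}},\qquad \Gamma_{N,g}^{(k)}=\binom Nk\Tr_{k+1\to N}\Gamma_{N,g}.
\]

Let $\mu_0$ be the law of $u=\sum_j\alpha_ju_j$, where the $\alpha_j$ are independent centered complex Gaussians with variances $\lambda_j^{-1}$. Since $q_0<2$, it lives on $\cH^{-1}=\{\sum_j\lambda_j^{-1}|\alpha_j|^2<\infty\}$, and the renormalized mass
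\[
\cM(u)=\sum_{j\geq1}\left(|\alpha_j|^2-\lambda_j^{-1}\right)
\]
converges almost surely. We impose $\cM=m$ by solving for $|\alpha_1|^2$.

\begin{definition}[\textbf{Gaussian measure at fixed renormalized mass}]\label{def:mu0m}\mbox{}\\
Let $Y_m=m+\lambda_1^{-1}-\sum_{j\geq2}(|\alpha_j|^2-\lambda_j^{-1})$ and
\[
\Psi_F(m)=\int_{\{Y_m>0\}}\lambda_1e^{-\lambda_1Y_m}\,F\Big(\sqrt{Y_m}\,\frac{\alpha_1}{|\alpha_1|}u_1+\sum_{j\geq2}\alpha_ju_j\Big)\,d\mu_0,\qquad f=\Psi_1 .
\]
For $m>-\Tr h^{-1}$ (any real $m$ if $q_0\geq1$), the probability measure $\mu_{0,m}$ is given by $\int F\,d\mu_{0,m}=\Psi_F(m)/f(m)$.
\end{definition}

By Lemma~\ref{lem:cond} below, $f$ is the density of $\cM$, and $\mu_{0,m}$ is the weak limit as $\eps\to0$ of the normalized measures $e^{-(\cM-m)^2/\eps}\mu_0$. This is the construction of~\cite{OQ,DR23,DR}. In particular, if $q_0<1$, then $\mu_{0,m}$ is the measure of~\cite{DR} on the sphere $\norm u_{L^2}^2=m+\Tr h^{-1}$.

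\begin{definition}[\textbf{The non-linear Gibbs measure}]\label{def:mu}\mbox{}\\
Let $u_\eps=e^{-\eps h}u$. Let $\varrho^\eps=\int|u_\eps|^2d\mu_0$ in the renormalized model and $\varrho^\eps=0$ in the bare model. We set
\[
W_\eps(u)=\frac12\int\left(|u_\eps|^2-\varrho^\eps\right)w*\left(|u_\eps|^2-\varrho^\eps\right),\qquad W=\lim_{\eps\to0}W_\eps\quad\text{in }L^2(\mu_{0,m}),
\]
and
\[
z_{g,m}=\int e^{-gW}d\mu_{0,m},\qquad d\mu_{g,m}=\frac{e^{-gW}}{z_{g,m}}\,d\mu_{0,m},\qquad \gamma^{(k)}_{g,m}=\int|u^{\otimes k}\rangle\langle u^{\otimes k}|\,d\mu_{g,m}(u).
\]
The last integral is defined through its matrix elements between tensor products of the $u_j$.
\end{definition}

Proposition~\ref{pro:classical} shows that these objects exist, and that $W=\frac12\int|u|^2\,(w*|u|^2)$ in the bare model.

\subsection{Semi-classical limit}

\begin{theorem}[\textbf{Mean-field limit at fixed particle number}]\label{thm:main}\mbox{}\\
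Under Assumptions~\ref{as:h} and~\ref{as:w}, consider either the renormalized or the bare model. Fix $g\in\R$ and $m>-\Tr h^{-1}$, and let $T\to\infty$ with
\begin{equation}\label{eq:N}
m_T:=\frac{N-N_T}T\longrightarrow m .
\end{equation}
Then
\begin{equation}\label{eq:main Z}
\frac{Z_{N,g}}{Z_{N,0}}\longrightarrow z_{g,m}\in(0,\infty),
\end{equation}
and, for every $k\geq1$,
\begin{equation}\label{eq:main DM}
\frac{k!}{T^k}\,\Gamma^{(k)}_{N,g}\longrightarrow\gamma^{(k)}_{g,m}
\end{equation}
in the Hilbert--Schmidt class $\gS^2$. If $d=1$ and $s>2$, then~\eqref{eq:main DM} holds in the trace class $\gS^1$.
\end{theorem}

If $d=1$ and $s>2$, then $N_T/T\to\Tr h^{-1}$, so~\eqref{eq:N} just says that $N/T$ has a positive limit. In the bare model, $w$ may then be any finite signed measure plus any bounded function. Dividing $g$ by the limit of $N/T$, we recover~\cite[Theorem~2.5]{DR}. The dilute regime is $w_T=\tau v(\tau\,\cdot)$, with $v\in L^1(\R)$ and $\tau=\tau(T)\to\infty$ at any speed. Its limit is the local cubic model with $w=(\int v)\delta_0$.

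The next statement shows that~\eqref{eq:cond} is optimal, endpoint included. We keep the conditions $q_0<2$ and $p>d/2$, which serve to define $\cM$ and $H_{N,g}$.

\begin{theorem}[\textbf{Optimality}]\label{thm:sharp}\mbox{}\\
Let $h_T$ satisfy Assumption~\ref{as:h} with $q_0<2$, and let $N$ be as in~\eqref{eq:N}. Suppose that $p\geq 1$, $p>d/2$ and $q_0+d/(2p)\geq2$. Let
\[
w_T=-\delta_0\quad\text{if }p=1,\qquad w_T(x)=-\frac{\mathbf 1_{\{|x|<1/2\}}}{|x|^{d/p}\,\bigl|\log|x|\bigr|}\in L^p\quad\text{if }p>1 .
\]
Then $Z_{N,g}/Z_{N,0}\to\infty$ for every $g>0$, both for $\varrho_T=\rho_T$ and for $\varrho_T=0$.
\end{theorem}

In a trap, the counter-term $w*\rho_T$ is not constant. Following~\cite[Section~5]{FKSS17}, it can be absorbed in the choice of $V_T$. This gives a result on the unmodified Hamiltonian~\eqref{eq:intro H}.

\begin{corollary}[\textbf{Traps without counter-term}]\label{cor:trap}\mbox{}\\
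Let $s<\infty$ and $1<p<\infty$ satisfy~\eqref{eq:cond}. Let $g\in\R$, and let $w_T=w\in L^p+L^\infty$ be real and even, with $\int\jx x^s|w|<\infty$. There are potentials $V_T$ as in Assumption~\ref{as:h} for which the renormalized $H_{N,g}$ differs from~\eqref{eq:intro H} by a constant. Hence~\eqref{eq:main DM} holds for the canonical Gibbs state of~\eqref{eq:intro H}.
\end{corollary}

For bounded $w$ this covers $s>2/3$ in 1D, $s>2$ in 2D and $s>6$ in 3D. These are all the traps with $\Tr h^{-2}<\infty$.

\begin{corollary}[\textbf{Ensembles with a particle number cut-off}]\label{cor:cut}\mbox{}\\
In the setting of Theorem~\ref{thm:main}, let $q_0\geq1$, and let $\chi$ be Riemann integrable with compact support. For every $k\geq0$ we have, in $\gS^2$,
\[
\Big(\sum_NZ_{N,0}\Big)^{-1}\sum_N\chi\Big(\frac{N-N_T}T\Big)Z_{N,g}\,\frac{k!}{T^k}\Gamma_{N,g}^{(k)}\longrightarrow\int_\R\chi(m)f(m)\,z_{g,m}\,\gamma_{g,m}^{(k)}\,dm ,
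\]
with the convention $\Gamma^{(0)}_{N,g}=\gamma^{(0)}_{g,m}=1$.
\end{corollary}

\subsection{Proof strategy}

We expand in powers of $g$. In the grand-canonical ensemble the $n$-th moment of the interaction grows like $(n!)^2$, and the series diverges. We show that at fixed $N$ this moment is at most $(Cn^\gamma)^n$ with $\gamma<1$, for all the orders $n$ that matter. Theorem~\ref{thm:main} then follows by passing to the limit in each term.

\textbf{First} we write the $n$-th canonical moment as a Fourier coefficient of the grand-canonical one, in which $h_T$ is replaced by $h_T+\kappa+\im\omega$. Wick's theorem applies to the latter. The result does not depend on $\kappa$, so we may choose a different $\kappa$ at each order.

\textbf{Second} we bound the Feynman diagrams and keep track of $\kappa$. Let $q$ be slightly larger than $\max(1,q_0)$. There are about $n^{2n}$ diagrams, and each vertex gains a factor $\kappa^{-2+d/(2p)}$. The cost of the shift by $\kappa$ is $e^{C\kappa^q}$. The choice $\kappa^q=n$ gives $(Cn^{2-(2-d/(2p))/q})^n$, and the exponent is less than $1$ precisely when $q+d/(2p)<2$.

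\textbf{Third} we treat the orders $n>T^q$, for which $\kappa$ would exceed $T$, by Sobolev's inequality and Cauchy's estimate.

\medskip

The diagrammatic approach to classical field limits is due to~\cite{FKSS17}; see also~\cite{Soh}. That a bound on the mass makes the series converge was used in~\cite{RS23,RS25,FR}, in the case where $w$ is bounded and the mass is finite, so that the interaction is bounded. The first step is the Darwin--Fowler method, and the use of spanning trees in the second is standard~\cite{Riv}. Order-dependent masses appear in resummation methods in physics~\cite{SZ}. The new point is that in the canonical ensemble such a choice changes nothing in the series, and gives bounds that are uniform in $T$ up to the optimal threshold.

\subsection{Possible extensions}

We do not treat three-body interactions. Theorem~\ref{thm:sharp} concerns the free energy as normalized in~\eqref{eq:main Z}. It does not exclude a limit beyond~\eqref{eq:cond} after further renormalization, for repulsive potentials or for weak attractive ones at the endpoint (compare~\cite{OOT}). Finally, when $q_0\geq1$ we expect~\eqref{eq:main DM} to hold in all the Schatten classes $\gS^q$ with $q>q_0$, but we prove it only for $q\geq2$.

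\section{The free canonical ensemble and the law of the mass}\label{sec:free}

We put $\eta=d/(2p)$. Condition~\eqref{eq:cond} implies $\eta<1$, and allows us to fix $q$ with
\begin{equation}\label{eq:q}
\max(1,q_0)<q<\min\left(2-\eta,\ 1+q_0/2\right).
\end{equation}
This section and Lemma~\ref{lem:tad} use only $\max(1,q_0)<q<2$. Constants may depend on the data and on $k$, but not on $T$, on the order $n$, or on the parameter $\zeta$ introduced below.

We write $\int F(r)\,d_Tr=T^{-1}\sum_{j\geq1}F(j/T)$, and $d_\infty r=dr$ on $(0,\infty)$. We often use the following fact on Riemann sums with values in a Banach space.
\begin{itemize}
\item[(R)] If $\norm{F_T(r)}\leq\chi(r)$ with $\chi$ non-increasing and integrable, then $\norm{\int F_T\,d_Tr}\leq\int_0^\infty\chi$. If in addition $F_T$ converges locally uniformly on $(0,\infty)$ to a continuous $F_\infty$, then $\int F_T\,d_Tr\to\int F_\infty\,dr$.
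\end{itemize}

\begin{lemma}[\textbf{Heat kernels}]\label{lem:heat}\mbox{}\\
The kernel $P_r=P_r^T$ of $e^{-rh_T}$ is continuous and symmetric, and
\begin{gather}
0\leq P_r(x,y)\leq\sqrt{P_r(x,x)P_r(y,y)}\leq Cr^{-d/2}e^{-cr},\qquad\int P_r(x,y)\,dy\leq1,\label{eq:heat1}\\
\Tr e^{-rh_T}+\sup_{x,y}P_r(x,y)+\sup_x\int P_r(x,y)\,dy\leq Cr^{-q_0}e^{-cr}\leq C'r^{-q}.\label{eq:heat2}
\end{gather}
In each of the norms $\sup_{x,y}\jx x^J\jx y^J|\cdot|$, the map $r\mapsto P_r^\infty$ is continuous, and $P_r^T\to P_r^\infty$ locally uniformly in $r>0$. The operator $h_T$ has at least $c\Lambda^{q_0}-1$ eigenvalues below $\Lambda$. If $d=1$ and $s<\infty$, then
\begin{equation}\label{eq:rho decay}
\int_0^\infty P_r(x,x)\,dr\leq C\jx x^{-s/2}.
\end{equation}
\end{lemma}

\begin{proof}
For $s=\infty$ this is classical, so let $s<\infty$. A Brownian bridge from $x$ to $x$ of duration $r\leq1$ leaves the ball $B(x,|x|/2)$ with probability at most $Ce^{-c|x|^2}$. The Feynman--Kac formula and the bound $h_T\geq c>0$ give
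\[
P_r(x,x)\leq Cr^{-d/2}\big(e^{-cr|x|^s}+e^{-c|x|^2}\big)\quad(r\leq1),\qquad P_r(x,x)\leq e^{-c(r-1)}P_1(x,x)\quad(r\geq1).
\]
With the Cauchy--Schwarz inequality and $V_T\geq 0$, this yields~\eqref{eq:heat1}--\eqref{eq:rho decay}. Dominated convergence in the Feynman--Kac formula gives continuity and convergence locally uniformly in $(r,x,y)$. The decay just proved upgrades this to the weighted norms. The eigenvalue count follows from Dirichlet bracketing on a cube of side $c\Lambda^{1/s}$.
\end{proof}

From now on $\zeta=\kappa+\im\omega$ with $\kappa\geq0$ and $\omega\in\R$. We let
\[
\phi_\infty(\zeta)=\int e^{-\zeta\cM}d\mu_0=\prod_{j}\frac{e^{\zeta/\lambda_j}}{1+\zeta/\lambda_j}.
\]

\begin{lemma}[\textbf{Conditioning by Fourier inversion}]\label{lem:cond}\mbox{}\\
We have $f(m)>0$ for $m>-\Tr h^{-1}$. Let $F$ be continuous and of polynomial growth on $\cH^{-1}$. Then $\Psi_F$ is continuous, and it is the density of the image of $F\mu_0$ under $\cM$. Moreover
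\begin{equation}\label{eq:inv cl}
\Psi_F(m)=\frac1{2\pi}\int_\R e^{\zeta m}\Big(\int e^{-\zeta\cM}F\,d\mu_0\Big)d\omega,\qquad\zeta=1+\im\omega,
\end{equation}
whenever the integrand is in $L^1(d\omega)$.
\end{lemma}

\begin{proof}
If $m>-\Tr h^{-1}$, the event $\{Y_m>0\}$ has positive probability: require finitely many $|\alpha_j|$ to be small, and apply Chebyshev's inequality to the rest of the series. The law of $Y_m$ has no atom, so $\Psi_F$ is continuous by dominated convergence. The variable $|\alpha_1|^2$ has density $\lambda_1e^{-\lambda_1y}$, and is independent of the phase of $\alpha_1$ and of the other $\alpha_j$. Since $\cM=m$ means $|\alpha_1|^2=Y_m$, the claim on the image measure is Fubini's theorem. Finally $e^{-\cM}F\in L^1(\mu_0)$, and~\eqref{eq:inv cl} is Fourier inversion for $e^{-m}\Psi_F(m)$.
\end{proof}

Let $\lambda_j^T$ be the eigenvalues of $h_T$, and
\[
\Xi_T(\zeta)=\sum_{N\geq0}e^{-\zeta N/T}Z_{N,0}=\prod_j\big(1-e^{-(\lambda_j^T+\zeta)/T}\big)^{-1},\qquad\phi_T(\zeta)=e^{\zeta N_T/T}\,\frac{\Xi_T(\zeta)}{\Xi_T(0)}.
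\]

\begin{lemma}[\textbf{Local limit theorem for the particle number}]\label{lem:llt}\mbox{}\\
We have $\phi_T\to\phi_\infty$ pointwise. For $\kappa\geq1$ and $|\omega|\leq\pi T\leq\infty$,
\begin{equation}\label{eq:phi}
|\phi_T(\zeta)|\leq\exp\left(C\kappa^q-c|\zeta|^{q_0}\right).
\end{equation}
Moreover $TZ_{N,0}/\Xi_T(0)-f(m_T)\to0$, uniformly for $m_T$ in bounded sets.
\end{lemma}

\begin{proof}
Expanding the logarithms, we find
\begin{equation}\label{eq:logXi}
\log\Xi_T(\zeta)=\int\frac{e^{-\zeta r}}r\Tr e^{-rh_T}\,d_Tr,\qquad
\log\phi_T(\zeta)=\int\frac{e^{-\zeta r}-1+\zeta r}r\Tr e^{-rh_T}\,d_Tr .
\end{equation}
The second formula also holds for $T=\infty$. Its integrand is at most $C\min(|\zeta|,|\zeta|^2r)\,r^{-q}$ in modulus. So (R) gives the convergence, and $\phi_T(\kappa)\leq e^{C\kappa^q}$. Next,
\[
\frac{|\phi_T(\zeta)|}{\phi_T(\kappa)}=\prod_j\left(1+\frac{\sin^2(\omega/2T)}{\sinh^2\big((\lambda_j^T+\kappa)/2T\big)}\right)^{-1/2}\leq 1.
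\]
This proves~\eqref{eq:phi} for $|\omega|\leq\kappa$. If $\kappa\leq|\omega|\leq\pi T$, each factor with $\lambda_j^T\leq|\omega|$ is at most $e^{-c}$, and there are at least $c|\omega|^{q_0}-1$ of them. This gives~\eqref{eq:phi} for $T<\infty$, hence for $T=\infty$. Finally, with $\zeta=1+\im\omega$,
\[
\frac{TZ_{N,0}}{\Xi_T(0)}=\frac1{2\pi}\int_{-\pi T}^{\pi T}e^{\zeta m_T}\phi_T(\zeta)\,d\omega .
\]
We conclude by dominated convergence and~\eqref{eq:inv cl} with $F=1$.
\end{proof}

\section{From the interacting canonical state to Feynman diagrams}\label{sec:exp}

\subsection{Reduction to bounded potentials}

The Gagliardo--Nirenberg inequality gives, as quadratic forms and for $0<\eps\leq1$,
\begin{equation}\label{eq:sob}
|v_T|(x-y)\leq-\eps\Delta_x+C\eps^{-\eta/(1-\eta)}.
\end{equation}
Hence $H_{N,g}$ is well defined and $Z_{N,g}<\infty$.

Fix $T$ and $N$, and mollify $v_T$ at scale $\delta$. As $\delta\to0$, this changes $\bW$ by a form bounded by $o(1)(H_{N,0}+1)$. For $p>1$ this follows from convergence in $L^p$. For $p=1$ it holds because $\varrho_T$ is uniformly continuous and $\xi\mapsto\int|\psi(y+\xi,y)|^2dy$ has $C^{1/2}$ norm at most $C\norm\psi_{H^1}^2$. The Hamiltonians thus converge in the norm resolvent sense while staying above $H_{N,0}/2-C_{N,T}$, so their exponentials converge in $\gS^1$.

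Choose $\delta(T)\to0$ so small that the left sides of~\eqref{eq:main Z} and~\eqref{eq:main DM} change by $o(1)$. The mollified potentials satisfy Assumption~\ref{as:w} with the same limit. To prove Theorem~\ref{thm:main} we may therefore assume that \emph{$w_T$ is a bounded function for each finite $T$}. None of our estimates depends on $\norm{w_T}_\infty$.

\subsection{The expansion}

Fix $k\geq0$. Since $\bW$ is now bounded at fixed $N$, we have an entire $\gS^1$-valued function
\begin{equation}\label{eq:K}
K_N(g):=\frac{k!}{T^k}\binom Nk\Tr_{k+1\to N}e^{-H_{N,g}/T}=\sum_{n\geq0}\frac{(-g)^n}{n!}K_{N,n}.
\end{equation}
For $k=0$ it equals $Z_{N,g}$. Define
\begin{gather*}
\sigma_{T,\zeta}(x)=\begin{cases}\int(e^{-\zeta r}-1)P_r(x,x)\,d_Tr&\text{in the renormalized model,}\\[2pt] \int e^{-\zeta r}P_r(x,x)\,d_Tr&\text{in the bare model,}\end{cases}\\
U_{T,\zeta}=w_T*\sigma_{T,\zeta},\qquad E_{T,\zeta}=\frac12\int\sigma_{T,\zeta}\,U_{T,\zeta}.
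\end{gather*}

\begin{definition}[\textbf{Diagrams}]\label{def:diag}\mbox{}\\
A diagram $G$ of order $n$ has $n$ labelled \emph{vertices}, $k$ \emph{sources} $y_1,\dots,y_k$ and $k$ \emph{sinks} $x_1,\dots,x_k$. Each vertex carries $0$, $1$ or $2$ labelled \emph{sites}, and $n_i$ is the number of vertices with $i$ sites. There is a set $\cE$ of oriented edges. Exactly one edge leaves each site and each source, exactly one enters each site and each sink, and no edge joins a site to itself. The edges thus form $k$ paths and a number $L$ of cycles, and each cycle has at least two edges.

For $r\in(0,\infty)^{\cE}$, the \emph{amplitude} $I_{G}(r)$ is the following function of the sources and sinks. Attach a variable in $X$ to each site, and the factor $P_{r_e}$ to each edge $e$. Attach $\frac12w_T(x-y)$, $U_{T,\zeta}(x)$ or $E_{T,\zeta}$ to each vertex with two sites $x,y$, one site $x$, or no site. Integrate the product over the site variables.
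\end{definition}

Give a time $t_i\in[0,1]$ to the sites of vertex $i$, and the time $0$ to the sources and sinks. Let $\theta_e\in(0,1]$ be the time of the head of $e$ minus the time of its tail, modulo $1$. We define a measure on $(0,\infty)^\cE$ by
\[
\int F\,d\gm_T=\int_{[0,1]^n}dt\ \frac1{T^{|\cE|}}\sum_{j\in\Z_{\geq0}^{\cE}}F\Big(\frac{\theta+j}T\Big),
\]
and let $\gm_\infty$ be the Lebesgue measure. With $|r|=\sum_er_e$, we set
\[
A_{T,n}(\zeta)=\sum_{G\text{ of order }n}\int e^{-\zeta|r|}I_G(r)\,d\gm_T(r),\qquad 1\leq T\leq\infty .
\]
We identify operators with their kernels, and $\gS^2$ with $L^2$.

\begin{lemma}[\textbf{Wick expansion at fixed particle number}]\label{lem:wick}\mbox{}\\
For every $\kappa\geq1$,
\begin{equation}\label{eq:inv}
\frac{T\,K_{N,n}}{\Xi_T(0)}=\frac1{2\pi}\int_{-\pi T}^{\pi T}e^{\zeta m_T}\,\phi_T(\zeta)\,A_{T,n}(\zeta)\,d\omega .
\end{equation}
\end{lemma}

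\begin{proof}
The formula computes a Fourier coefficient in $\omega$ of the identity
\begin{equation}\label{eq:gen}
\sum_{N\geq0}e^{-\zeta N/T}K_{N,n}=\Xi_T(\zeta)A_{T,n}(\zeta),
\end{equation}
which we now prove. The series converges absolutely, since $\norm{K_{N,n}}_{\gS^1}\leq C_{T,n}(1+N)^{2n+k}Z_{N,0}$. By analyticity we may take $\zeta$ real. On the Fock space, let $\bK=d\Gamma(h_T+\zeta)/T$. By Duhamel's formula, the left side of~\eqref{eq:gen} has the kernel
\[
\frac{n!}{T^k}\int_{1>t_1>\dots>t_n>0}\Tr\left[e^{-(1-t_1)\bK}\,\bW\, e^{-(t_1-t_2)\bK}\,\bW\cdots\bW\, e^{-t_n\bK}\,a_{y_1}^\dagger\cdots a_{y_k}^\dagger a_{x_k}\cdots a_{x_1}\right]dt .
\]
Here $\bW$ is the normal ordering of
\[
\frac12\iint w_T(x-y)\left(T^{-1}a_x^\dagger a_x-\varrho_T(x)\right)\left(T^{-1}a_y^\dagger a_y-\varrho_T(y)\right)dx\,dy .
\]
We apply Wick's theorem in the quasi-free state $e^{-\bK}/\Xi_T(\zeta)$, as in~\cite[Section~2]{FKSS17}. The contraction of $T^{-1/2}a_y^\dagger$ at time $t'$ with $T^{-1/2}a_x$ at time $t$ is
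\[
\frac1T\,\frac{e^{-\theta(h_T+\zeta)/T}}{1-e^{-(h_T+\zeta)/T}}(x,y)=\frac1T\sum_{Tr\in\theta+\Z_{\geq0}}e^{-\zeta r}P_r(x,y),
\]
where $\theta\in(0,1]$ equals $t-t'$ modulo $1$. At equal times $\theta=1$, by normal ordering. Each factor $T^{-1}a_x^\dagger a_x-\varrho_T(x)$ is replaced by $-\varrho_T(x)$, or contracted with itself, or contracted with other operators. The first two options add up to $\sigma_{T,\zeta}(x)$, and the third produces a site. This gives the diagrams of Definition~\ref{def:diag}. Their sum is symmetric in $t$, so $n!$ times the integral over the simplex is the integral over the cube.
\end{proof}

\begin{lemma}[\textbf{Self-contractions}]\label{lem:tad}\mbox{}\\
For $\kappa\geq1$ we have $\norm{U_{T,\zeta}}_\infty\leq C|\zeta|^{q-1}$ and $|E_{T,\zeta}|\leq C|\zeta|^{2q-2}$. As $T\to\infty$ with $\zeta$ fixed, $U_{T,\zeta}\to U_{\infty,\zeta}$ uniformly and $E_{T,\zeta}\to E_{\infty,\zeta}$.
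\end{lemma}

\begin{proof}
Let $\mathcal Y=L^{p_2}\cap L^\infty$. We take $p_2=1$, except in the bare model with $s\leq2$, where $2/p_2=2-1/p_1<s$. By Young's inequality,
\[
\norm{w_T*\sigma}_\infty\leq C\norm\sigma_{\mathcal Y},\qquad\Big|\int\sigma'\,(w_T*\sigma)\Big|\leq C\norm\sigma_{\mathcal Y}\norm{\sigma'}_{\mathcal Y}.
\]
We claim that $\norm{\sigma_{T,\zeta}}_{\mathcal Y}\leq C|\zeta|^{q-1}$ and that $\sigma_{T,\zeta}\to\sigma_{\infty,\zeta}$ in $\mathcal Y$. In the renormalized model this is (R) with $\chi=C\min(1,|\zeta|r)r^{-q}$. In the bare model, (R) with $\chi=Cr^{-1/2}e^{-cr}$ gives the claim in $L^\infty$, which suffices if $s=\infty$. If $s<\infty$ we also use $|\sigma_{T,\zeta}|\leq C\jx x^{-s/2}\in L^{p_2}$. This follows from~\eqref{eq:rho decay}, because $P_r(x,x)$ decreases with $r$.

It remains to replace $v_T$ by $v_\infty$, which is immediate if $p>1$. If $p=1$, the function $\sigma_{\infty,\zeta}$ is bounded and uniformly continuous. Tightness and the Arzel\`a--Ascoli theorem then give $(v_T-v_\infty)*\sigma_{\infty,\zeta}\to0$ uniformly. For $E$, we test $v_T$ against the bounded continuous function $\xi\mapsto\int\sigma_{\infty,\zeta}(x+\xi)\sigma_{\infty,\zeta}(x)\,dx$.
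\end{proof}

\section{Bounds on the diagrams}\label{sec:diag}

Let $I_G^+$ be the amplitude with weight $|v_T|+\norm b_\infty$ at the vertices with two sites, and weight $1$ at the others. By Lemma~\ref{lem:tad},
\begin{equation}\label{eq:I+}
|I_G(r)|\leq C^n|\zeta|^{(q-1)(2n_0+n_1)}I_G^+(r).
\end{equation}

\subsection{Diagrams without sources}

Let $k=0$. For a cycle $\ell$ we write $R_\ell=\sum_{e\in\ell}r_e$. We call $S\subset\cE$ \emph{admissible} if
\begin{enumerate}
\item[(i)] each edge of $S$ enters a vertex with two sites, and no two of them enter the same vertex;
\item[(ii)] each cycle has an edge outside $S$.
\end{enumerate}

\begin{lemma}[\textbf{Integration over the positions}]\label{lem:space}\mbox{}\\
For every $r$ there is an admissible set $S$ such that
\[
I_G^+(r)\leq C^n\prod_\ell R_\ell^{-q}\prod_{e\in S}r_e^{-\eta}.
\]
\end{lemma}

\begin{proof}
\noindent\textbf{Step 1. Reduction.} Expand the weights $|v_T|+\norm b_\infty$, and consider the largest of the $2^{n_2}$ terms. Integrate out all the sites with constant weight, using the semigroup property. A cycle that loses all its sites gives $\Tr e^{-R_\ell h_T}\leq CR_\ell^{-q}$. In the other cycles some consecutive edges merge, and cycles with a single edge may appear.

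It suffices to prove the bound for this reduced diagram. Indeed, a merged edge in $S$ can be replaced by its last constituent, which is shorter and enters the same vertex. We may also treat each connected component separately. So consider a connected diagram with $j$ vertices, all of weight $|v_T|$, and let $I$ be its amplitude.

The measure $\prod_eP_{r_e}$ on the site variables has total mass $\prod_\ell\Tr e^{-R_\ell h_T}$. By H\"older's inequality,
\[
I\leq\Big(\prod_\ell CR_\ell^{-q}\Big)^{1-1/p}J^{1/p},
\]
where $J$ is the amplitude in which $|v_T|$ is replaced by the finite measure $|v_T|^p$.

\medskip

\noindent\textbf{Step 2. A spanning tree.} Choose a longest edge $e_\ell$ in each cycle, and let $e_*$ be one of these edges. The oriented graph on the vertices is connected, and all its in- and out-degrees equal two. It is therefore strongly connected, and has a spanning tree $\mathcal T$ oriented away from the vertex that $e_*$ enters. Each vertex receives exactly one edge of $\mathcal T\cup\{e_*\}$, and exactly one other edge. Let $S$ consist of these other edges, with the $e_\ell$ excluded. Then $S$ is admissible.

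For the edges outside $\mathcal T\cup\{e_*\}$, we bound $P_{r_e}$ by $Cr_e^{-d/2}$ if $e\in S$, and by $Cr_e^{-q}$ if $e$ is one of the $e_\ell$. If $e_*$ joins the sites $x$ and $y$, we use $2P(x,y)\leq P(x,x)+P(y,y)$, and consider for instance the first term.

The edges of $\mathcal T$ and the $j$ interaction lines form a tree on the sites. We integrate from its leaves to the root $x$. An interaction line gives a factor at most $C$. An edge of $\mathcal T$ gives a factor at most $1$, and also at most $Cr_e^{-q}$ by~\eqref{eq:heat2}; we use the second bound for the $e_\ell$. The root gives $\Tr e^{-r_{e_*}h_T}\leq Cr_{e_*}^{-q}$. Hence
\[
J\leq C^j\prod_\ell r_{e_\ell}^{-q}\prod_{e\in S}r_e^{-d/2}.
\]
If $\ell$ has $|\ell|$ edges, then $r_{e_\ell}^{-q}\leq|\ell|^qR_\ell^{-q}\leq4^{|\ell|}R_\ell^{-q}$. The lemma follows.
\end{proof}

\begin{lemma}[\textbf{Integration over the times}]\label{lem:time}\mbox{}\\
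Let $k=0$ and $1\leq\kappa\leq T$, with $\kappa<\infty$. Then
\[
\int e^{-\kappa|r|/2}I_G^+\,d\gm_T\leq C^n\kappa^{qL-n_1-(2-\eta)n_2}.
\]
For fixed $G$ and $\kappa=1$, the contribution of $r\notin[\delta,\delta^{-1}]^\cE$ tends to $0$ with $\delta+T^{-1}$.
\end{lemma}

\begin{proof}
There are at most $4^n$ admissible sets, so it suffices to integrate the bound of Lemma~\ref{lem:space} for a fixed $S$. Let $\beta=(q+\eta)/2$, so that $\eta<\beta<1$. On the support of $\gm_T$, each $TR_\ell$ is a positive integer, and hence $2R_\ell\geq r_e+T^{-1}$ for $e\in\ell$. In each cycle we choose an edge $e\notin S$ and a second edge $e'$, and use
\[
R_\ell^{-q}\leq4\,(r_e+T^{-1})^{-\beta}(r_{e'}+T^{-1})^{-(q-\beta)}.
\]
The integrand is then at most $C^n\prod_e\chi_e(r_e)$, where
\[
\chi_e(r)=e^{-\kappa r/2}(r+T^{-1})^{-\beta_e}\,r^{-\eta_e},\qquad\eta_e=\eta\mathbf 1_{e\in S},\qquad\beta_e+\eta_e\leq\beta,\qquad\sum_e\beta_e=qL .
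\]
Since $\chi_e$ decreases and $\kappa\leq T$,
\begin{equation}\label{eq:edge}
\frac1T\sum_{j\geq0}\chi_e\Big(\frac{\theta_e+j}T\Big)\leq T^{\beta_e+\eta_e-1}\theta_e^{-\eta_e}+\int_0^\infty\chi_e\leq C\kappa^{\beta_e+\eta_e-1}\theta_e^{-\eta_e}.
\end{equation}
As $|\cE|=n_1+2n_2$ and $|S|\leq n_2$, the powers of $\kappa$ multiply to at most the claimed one. For $T=\infty$ the factors $\theta_e$ are absent. For $T<\infty$ it remains to show that
\[
\int_{[0,1]^n}\prod_{e\in S}\theta_e^{-\eta}\,dt\leq C^n.
\]
By (i), the graph defined by $S$ on the vertices has in-degrees at most one. Its circuits are therefore oriented and disjoint. Along a circuit with $j$ edges, $\sum\theta_e$ is a positive integer, so some $\theta_e$ is at least $1/j$. We sum over the choice of this edge and delete it, at a total cost $j^{1+\eta}\leq4^j$. What remains is a forest, on which the $\theta_e$ are independent and uniform. Each of its edges contributes $(1-\eta)^{-1}$.

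For the last claim, restrict the sum in~\eqref{eq:edge} to $r_e\notin[\delta,\delta^{-1}]$ for one edge. With $\kappa=1$, the right side becomes $C(\delta+T^{-1})^{1-\beta}\theta_e^{-\eta_e}$.
\end{proof}

\subsection{Diagrams with sources}

\begin{lemma}[\textbf{Hilbert--Schmidt bounds}]\label{lem:HS}\mbox{}\\
Let $k\geq0$ and $1\leq\kappa\leq T$, with $\kappa<\infty$. Then
\[
\Big\|\int e^{-\kappa|r|}I_G^+\,d\gm_T\Big\|_{L^2(X^{2k})}\leq C^{n+1}\kappa^{q(L+k/2)-n_1-(2-\eta)n_2}.
\]
For fixed $G$ and $\kappa=1$, the contribution of $r\notin[\delta,\delta^{-1}]^\cE$ tends to $0$ in $L^2$ with $\delta+T^{-1}$.
\end{lemma}

\begin{proof}
A path without sites is a tensor factor of norm at most $\int e^{-r}\norm{P_r}_{L^2}d_Tr$. Since $\norm{P_r}_{L^2}\leq Cr^{-q/2}$ and $q<2$, such paths can be discarded in both claims.

Write the squared norm as a double integral, over two copies of $G$. In the second copy, reverse all the edges and replace $t$ by $-t$ modulo $1$. This leaves the $\theta_e$ unchanged. Integrating over a source or a sink merges two edges, of lengths $r'$ and $r''$, into one edge of length $r=r'+r''$. The number $Tr$ is again congruent to the time of the head minus the time of the tail. At fixed times, each value of $r$ comes from at most $Tr+1$ pairs $(r',r'')$, and
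\[
T^{-1}(Tr+1)e^{-\kappa r}\leq Ce^{-\kappa r/2}.
\]
The squared norm is thus at most $C\int e^{-\kappa|r|/2}I^+_{\widetilde G}\,d\gm_T$, where the glued diagram $\widetilde G$ has no sources. It has $2n_i$ vertices with $i$ sites, and at most $2L+k$ cycles, each with at least two edges. Lemma~\ref{lem:time} gives the bound.

If an edge of $G$ is restricted to $r_e<\delta$ (or to $r_e>\delta^{-1}$) in both copies, then an edge of $\widetilde G$ is shorter than $2\delta$ (or longer than $\delta^{-1}$). So the second claim also follows from Lemma~\ref{lem:time}.
\end{proof}

\begin{lemma}[\textbf{Convergence of the diagrams}]\label{lem:conv}\mbox{}\\
For fixed $n$ and $\zeta=1+\im\omega$, we have $\norm{A_{T,n}(\zeta)}_{\gS^2}\leq C_n|\zeta|^{2n}$ and $A_{T,n}(\zeta)\to A_{\infty,n}(\zeta)$ in $\gS^2$.
\end{lemma}

\begin{proof}
The bound follows from~\eqref{eq:I+} and Lemma~\ref{lem:HS}. By that lemma, it suffices to prove the convergence for one diagram and for $r\in[\delta,\delta^{-1}]^\cE$.

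In this region the heat kernels provide a factor $\jx x^{-J}$, with $J$ arbitrary, at each site, source and sink. Also $\iint|w_T|(x-y)\jx x^{-J}\jx y^{-J}\leq C$ for $J>d$. The amplitude is therefore an $L^2$-valued multilinear function of the edge kernels (in the weighted norms of Lemma~\ref{lem:heat}), of $U\in L^\infty$ and of $E$, with a bound uniform in $T$. By Lemmas~\ref{lem:heat} and~\ref{lem:tad} we may replace these arguments by their limits. The resulting functions of $r$ are equicontinuous.

For fixed $r$ we may then replace $v_T$ by $v_\infty$. This is clear if $p>1$. If $p=1$, expand $w_T=v_T+b$ and fix the sources and sinks. Each term is the integral of a bounded continuous function of the relative coordinates against a tensor power of $v_T$. It converges by tightness and the Stone--Weierstrass theorem. Dominated convergence in the sources and sinks gives convergence in $L^2$.

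Thus $I_G$ converges uniformly on $[\delta,\delta^{-1}]^\cE$ to its value at $T=\infty$, which is continuous. For each $t$, the sum defining $\gm_T$ is a Riemann sum of mesh $1/T$. The claim follows.
\end{proof}

\section{Summation of the series}\label{sec:sum}

In this section $N$ satisfies~\eqref{eq:N} and $T$ is large. By Lemmas~\ref{lem:cond} and~\ref{lem:llt},
\begin{equation}\label{eq:Z0}
TZ_{N,0}\geq c\,\Xi_T(0)\geq c .
\end{equation}

\subsection{Moderate orders}

\begin{proposition}[\textbf{Canonical moments of the interaction}]\label{pro:mom}\mbox{}\\
There is $\gamma<1$ such that
\begin{equation}\label{eq:mom}
\norm{K_{N,n}}_{\gS^2}\leq(Cn^\gamma)^nZ_{N,0}\qquad\text{for }1\leq n\leq T^q.
\end{equation}
For fixed $n\geq0$ we have, in $\gS^2$,
\begin{equation}\label{eq:Bn}
\frac{K_{N,n}}{Z_{N,0}}\longrightarrow B_n:=\frac1{2\pi f(m)}\int_\R e^{\zeta m}\phi_\infty(\zeta)A_{\infty,n}(\zeta)\,d\omega,\qquad\zeta=1+\im\omega .
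\end{equation}
In particular $\norm{B_n}_{\gS^2}\leq(Cn^\gamma)^n$ for all $n\geq1$.
\end{proposition}

\begin{proof}
The limit follows from~\eqref{eq:inv} with $\kappa=1$, Lemmas~\ref{lem:llt} and~\ref{lem:conv}, and dominated convergence.

For~\eqref{eq:mom} we use~\eqref{eq:inv} with
\[
\boxed{\kappa=n^{1/q}\in[1,T].}
\]
Fix the number of sites of each vertex, which can be done in $3^n$ ways, and let $j=n_1+2n_2+k$. If we identify each source with the sink of the same index, a diagram becomes a permutation of $j$ points with at least $L$ cycles. The generating function of the number of cycles of a permutation gives
\[
\sum_G\kappa^{qL}=\sum_Gn^L\leq n(n+1)\cdots(n+j-1)\leq C^nn^{n_1+2n_2}=C^n\kappa^{q(n_1+2n_2)}.
\]
We combine this with~\eqref{eq:I+} and Lemma~\ref{lem:HS}, and use $\kappa^{qk/2}\leq C^n$ and $\kappa\leq|\zeta|$:
\begin{align*}
\norm{A_{T,n}(\zeta)}_{\gS^2}&\leq C^n\max_{n_0+n_1+n_2=n}|\zeta|^{(2q-2)n_0}\,(|\zeta|\kappa)^{(q-1)n_1}\,\kappa^{(2q-2+\eta)n_2}\\
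&\leq C^n\left(|\zeta|^{(2q-2)n}+\kappa^{(2q-2+\eta)n}\right).
\end{align*}
By~\eqref{eq:phi}, $|e^{\zeta m_T}\phi_T(\zeta)|\leq C^ne^{-c|\zeta|^{q_0}}$. Moreover $|\zeta|^{(2q-2)n}e^{-c|\zeta|^{q_0}/2}\leq(Cn)^{(2q-2)n/q_0}$. Integrating over $\omega$ and using~\eqref{eq:Z0}, we obtain~\eqref{eq:mom} with
\[
\gamma=\max\left(\frac{2q-2}{q_0},\ \frac{2q-2+\eta}q\right).
\]
This is less than $1$ by~\eqref{eq:q}.
\end{proof}

\subsection{The interacting Gibbs measure}

\begin{proposition}[\textbf{Classical moments}]\label{pro:classical}\mbox{}\\
The variables $W_\eps$ converge in $L^n(\mu_{0,m})$ for all $n<\infty$. Their limit satisfies $e^{a|W|}\in L^1(\mu_{0,m})$ for all $a>0$, and
\begin{equation}\label{eq:class mom}
B_n=\int W^n\,|u^{\otimes k}\rangle\langle u^{\otimes k}|\,d\mu_{0,m},\qquad\sum_{n\geq0}\frac{(-g)^n}{n!}B_n=z_{g,m}\gamma_{g,m}^{(k)}.
\end{equation}
In the bare model, $W=\frac12\int|u|^2\,(w*|u|^2)$ almost surely.
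\end{proposition}

\begin{proof}
Since $|u_\eps(x)|\leq C_\eps\norm u_{\cH^{-1}}P_\eps(x,x)^{1/2}$, each $W_\eps$ is a continuous polynomial on $\cH^{-1}$. Let $\psi,\psi'$ be tensor products of $k$ eigenfunctions, let $0<\eps_i\leq1$, and let
\[
F=W_{\eps_1}\cdots W_{\eps_n}\,\langle\psi,u^{\otimes k}\rangle\langle u^{\otimes k},\psi'\rangle .
\]
For real $\zeta>0$, the measure $e^{-\zeta\cM}\mu_0/\phi_\infty(\zeta)$ is Gaussian, with covariance $(h+\zeta)^{-1}=\int_0^\infty e^{-\zeta r}e^{-rh}dr$. The classical Wick theorem and analytic continuation give
\[
\int e^{-\zeta\cM}F\,d\mu_0=\phi_\infty(\zeta)\,\langle\psi,A_n^\eps(\zeta)\psi'\rangle,
\]
where $A_n^\eps$ differs from $A_{\infty,n}$ in two ways.

First, at vertex $i$, the kernel $P_r(x,x)$ in $\sigma_{\infty,\zeta}$ becomes $P_{r+2\eps_i}(x,x)\leq P_r(x,x)$. By the proof of Lemma~\ref{lem:tad}, the resulting $U$ and $E$ obey the same bounds, and converge to $U_{\infty,\zeta}$ and $E_{\infty,\zeta}$ as $\eps_i\to0$. Second, each $P_{r_e}$ becomes $P_{r_e+\eps_e}$, where $\eps_e$ is the sum of the $\eps_i$ at the ends of $e$ (sources and sinks count as $0$). After a translation, this restricts the integral to $r_e>\eps_e$ and multiplies it by $e^{\zeta\sum_e\eps_e}$.

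Let $\zeta=1+\im\omega$. By Lemma~\ref{lem:HS} with $T=\infty$, the norm of $A_n^\eps(\zeta)$ is at most $C_n|\zeta|^{2n}$, and $A_n^\eps(\zeta)\to A_{\infty,n}(\zeta)$ as $\max_i\eps_i\to0$. Hence~\eqref{eq:phi} and~\eqref{eq:inv cl} give
\[
\int F\,d\mu_{0,m}\longrightarrow\langle\psi,B_n\psi'\rangle\qquad\text{as }\max_i\eps_i\to0 .
\]
Taking $k=0$ and expanding the power, we find $\int(W_\eps-W_{\eps'})^{2n}d\mu_{0,m}\to0$ as $\eps,\eps'\to0$. So $W_\eps$ converges in every $L^n$. The $\alpha_j$ have moments of all orders under $\mu_{0,m}$, and the first identity in~\eqref{eq:class mom} follows. The bound on $B_{2n}$ for $k=0$ shows that $\cosh(aW)$ is integrable for all $a$. The second identity then follows by dominated convergence in each matrix element.

In the bare model, $u$ is almost surely a continuous function. Under $\mu_{0,m}$, the law of $(\alpha_j)_{j\geq2}$ has a bounded density with respect to the Gaussian one. It follows that $u_\eps(x)\to u(x)$ in $L^4(\mu_{0,m})$ for each $x$, with norms at most $C\rho(x)^{1/2}$, where $\rho(x)=h^{-1}(x,x)$. As in Lemma~\ref{lem:tad}, $\int\rho\,(|w|*\rho)<\infty$. Dominated convergence gives $W_\eps\to\frac12\int|u|^2(w*|u|^2)$ in $L^1(\mu_{0,m})$.
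\end{proof}

\subsection{Large orders and conclusion}

\begin{lemma}[\textbf{Tail of the series}]\label{lem:tail}\mbox{}\\
For every $g\in\R$, we have $\displaystyle\frac1{Z_{N,0}}\sum_{n>T^q}\frac{|g|^n}{n!}\norm{K_{N,n}}_{\gS^1}\to0$.
\end{lemma}

\begin{proof}
Summing~\eqref{eq:heat2} over $r=j/T$ gives
\[
M:=1+N/T+\norm{\varrho_T}_{L^1\cap L^\infty}\leq CT^{q-1}.
\]
Let $a\geq1$. The terms of $\bW$ that contain $b$ or $\varrho_T$ are bounded by $CM^2$. For the others we use~\eqref{eq:sob} with $\eps=1/(2aM)$, and obtain
\[
a|\bW|\leq\frac{H_{N,0}}{2T}+C_aM^{\frac{2-\eta}{1-\eta}}.
\]
The last term is $o(T^q)$, because $(q-1)(2-\eta)<q(1-\eta)$ is equivalent to $q+\eta<2$. As in~\eqref{eq:logXi}, we also have
\[
\log\Tr e^{-H_{N,0}/2T}\leq\sum_{j\geq1}j^{-1}\Tr e^{-jh_T/2T}\leq CT^q .
\]
For complex $g'$ with $|g'|=a$, Trotter's formula and H\"older's inequality now give
\[
\big\|e^{-H_{N,g'}/T}\big\|_{\gS^1}\leq\Tr e^{-H_{N,\operatorname{Re}g'}/T}\leq e^{C_0T^q}\qquad\text{for }T\geq T_a,
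\]
where $C_0$ does not depend on $a$. By Cauchy's estimate, $\norm{K_{N,n}}_{\gS^1}/n!\leq a^{-n}M^ke^{C_0T^q}$. We choose $a=(1+|g|)e^{C_0+1}$ and use~\eqref{eq:Z0}. The quantity in the statement is then at most $CTM^ke^{-T^q}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Divide~\eqref{eq:K} by $Z_{N,0}$. The terms with $n>T^q$ are negligible by Lemma~\ref{lem:tail}. By Proposition~\ref{pro:mom} the other terms converge, and are dominated by the summable sequence $(C|g|n^\gamma)^n/n!$. With~\eqref{eq:class mom} this gives
\[
\frac{Z_{N,g}}{Z_{N,0}}\,\frac{k!}{T^k}\Gamma_{N,g}^{(k)}=\frac{K_N(g)}{Z_{N,0}}\longrightarrow z_{g,m}\gamma_{g,m}^{(k)}\qquad\text{in }\gS^2 .
\]
The case $k=0$ is~\eqref{eq:main Z}, and~\eqref{eq:main DM} follows.

If $d=1$ and $s>2$, then $q_0<1$, and (R) gives $N/T\to m+\Tr h^{-1}$. This is the value of $\norm u_{L^2}^2$ almost surely for $\mu_{g,m}$, so the traces converge in~\eqref{eq:main DM}. For non-negative operators, weak convergence together with convergence of the traces implies convergence in $\gS^1$, see~\cite[Addendum~H]{Simon}.
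\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cut}]
Let $F_T(m)=TK_N(g)/\Xi_T(0)$ with $N=\lfloor N_T+mT\rfloor$. By Theorem~\ref{thm:main} and Lemma~\ref{lem:llt}, $F_T(m')\to f(m)z_{g,m}\gamma_{g,m}^{(k)}$ as $(T,m')\to(\infty,m)$, for every $m\in\R$. By compactness, $F_T$ is bounded on bounded sets, uniformly for large $T$. The left side in the corollary equals $\int\chi_TF_T\,dm$, where $\chi_T(m)=\chi((N-N_T)/T)$. Since $\chi_T\to\chi$ almost everywhere, dominated convergence concludes the proof.
\end{proof}

\section{Optimality of the condition}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
We fix any $q$ with $\max(1,q_0)<q<2$, and write $w=w_T$. By the Gibbs variational principle,
\[
\log\frac{Z_{N,g}}{Z_{N,0}}\geq-g\Tr[\bW\,\Gamma_{N,0}].
\]
For bounded potentials, the trace equals $K_{N,1}/Z_{N,0}$ with $k=0$. The formulas of Section~\ref{sec:exp} for this quantity extend to our $w$ by mollification, because the one- and two-body densities of $\Gamma_{N,0}$ are continuous and decay rapidly.

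There are two diagrams. The first has no site and equals $E_{T,\zeta}$. If $\varrho_T=\rho_T$, it contributes $O(1)$ to the trace, by~\eqref{eq:inv} and Lemmas~\ref{lem:llt} and~\ref{lem:tad}. If $\varrho_T=0$, it is a power series in $e^{-\zeta/T}$ with non-positive coefficients, so its contribution is non-positive by~\eqref{eq:gen}. The second diagram is a cycle through two sites. Reading off its coefficient in~\eqref{eq:gen}, we find
\[
-\Tr[\bW\,\Gamma_{N,0}]\geq-C+\frac12\iint\frac{Z_{N-T(r+r'),0}}{Z_{N,0}}\Big(\iint|w|(x-y)P_r(x,y)P_{r'}(x,y)\,dx\,dy\Big)d_Tr\,d_Tr',
\]
with $Z_{N',0}=0$ for $N'<0$. All the terms are non-negative, and we keep those with $r\leq r'\leq2r\leq2r_0$, for a small fixed $r_0$. By Lemma~\ref{lem:llt} and the continuity of $f$, the ratio of partition functions is then at least $1/2$ for large $T$.

The Feynman--Kac formula gives $P_r(x,y)P_{r'}(x,y)\geq cr^{-d}$ when $|x-y|\leq\sqrt r$ and $x$ lies in a set of volume $cr^{-d/s}$. This set is the ball $\{|x|\leq r^{-1/s}\}$ if $s<\infty$, and a fixed interior cube if $s=\infty$. Moreover the mass of $|w|$ in the ball of radius $\sqrt r$ is at least $cr^{d/2-\eta}/|\log r|$. Hence
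\[
-\Tr[\bW\,\Gamma_{N,0}]\geq-C+c\int_{r\leq r_0}\frac{r^{1-q_0-\eta}}{|\log r|}\,d_Tr .
\]
This tends to infinity with $T$, because $q_0+\eta\geq2$.
\end{proof}

\appendix

\section{The counter-term in a trap}

We adapt the fixed point argument of~\cite[Section~5]{FKSS17}.

\begin{proof}[Proof of Corollary~\ref{cor:trap}]
Let $\nu\geq1$ and $\Omega(x)=|x|^s+\nu$. Then $\Omega(x+y)\leq C\jx y^s\Omega(x)$, with $C$ independent of $\nu$. Write $\norm V_\Omega=\sup|V|/\Omega$, and let $P_r^V$ be the heat kernel of $-\Delta+V$. If $V,V'\geq\nu/2$, the Feynman--Kac formula gives
\begin{align*}
\big|P_r^V(x,x)-P_r^{V'}(x,x)\big|&\leq Cr^{1-d/2}(1+r^{s/2})e^{-\nu r/2}\,\Omega(x)\norm{V-V'}_\Omega\\
&\leq Cr^{-1/2}e^{-\nu r/4}\,\Omega(x)\norm{V-V'}_\Omega .
\end{align*}
On the complete metric space $\mathcal B$ of continuous $V$ with $\norm{V-\Omega}_\Omega\leq1/2$, define
\[
\Phi_T(V)=\Omega+g\,w*D_T[V],\qquad D_T[V](x)=\int\left(P_r^V(x,x)-P_r^\nu(x,x)\right)d_Tr,\qquad 1\leq T\leq\infty,
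\]
where $P^\nu_r$ corresponds to the constant potential $\nu$. By (R) and the assumption $\int\jx x^s|w|<\infty$,
\[
\norm{\Phi_T(V)-\Omega}_\Omega\leq C\nu^{-1/2},\qquad\norm{\Phi_T(V)-\Phi_T(V')}_\Omega\leq C\nu^{-1/2}\norm{V-V'}_\Omega .
\]
We fix $\nu$ so large that every $\Phi_T$ is a $\frac12$-contraction of $\mathcal B$, and let $V_T$ be its fixed point. Since $P_r^\nu(x,x)$ does not depend on $x$, the function $V_T-g\,w*\rho_T-|x|^s$ is constant for $T<\infty$. So $H_{N,g}$ and~\eqref{eq:intro H} differ by a constant.

It remains to show that $V_T\to V_\infty$ locally uniformly. Suppose that $V'_T\in\mathcal B$ converges locally uniformly to $V'_\infty$. By (R), $D_T[V'_T]\to D_\infty[V'_\infty]$ pointwise, with $|D_T[V_T']|\leq C\Omega$. The convolutions with $w$ then converge pointwise. They are locally equicontinuous, because translations are continuous in $L^1(\jx x^sdx)$. Hence $\Phi_T(V'_T)\to\Phi_\infty(V'_\infty)$ locally uniformly. By induction, the same holds for each iterate $\Phi_T^j(\Omega)$. Since $\|V_T-\Phi_T^j(\Omega)\|_\Omega\leq2^{-j}$ for all $T$, the proof is complete.
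\end{proof}

\end{document}
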